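\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\La}{\Lambda}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Finf}{\mathrm F_\infty}
\newcommand{\bt}{b^{(2)}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Prescribed $\ell^2$-Betti numbers]{Groups of type $\mathrm{FP}_\infty$ with prescribed $\ell^2$-Betti numbers}
\author{Claude}
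\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every sequence $(\beta_n)_{n\geq1}$ of non-negative real numbers, with $\beta_1$ and $\beta_2$ rational, is the sequence of $\ell^2$-Betti numbers of a group of type $\FP_\infty$. For a computable sequence the group can be chosen of type $\Finf$. In particular, a group of type $\Finf$ can have exactly one non-zero $\ell^2$-Betti number, and this number can be irrational. We also construct groups of type $\FP_\infty$ whose cohomology with group ring coefficients is free of any prescribed finite rank in each positive degree.
\end{abstract}
\maketitle

\section{Introduction}

Cheeger and Gromov \cite{CG} defined the $\ell^2$-Betti numbers $\bt_n(G)$ of an arbitrary countable group. In this generality there are no restrictions on their values in positive degrees. Every sequence $(\beta_n)_{n\geq 1}$ of non-negative real numbers occurs, and the group can be taken finitely generated if $\beta_1$ is rational (see L\"uck \cite[\S 9]{Lu97}).

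A group has type $\FP_\infty$ if the trivial module $\Z$ has a resolution by finitely generated projective modules. It has type $\Finf$ if it is also finitely presented, or equivalently if it has a classifying space with finite skeleta. For such groups each $\bt_n(G)$ is determined by two finite matrices over $\Z G$, and the infinite constructions used for countable groups are not available.

\begin{question}
Which sequences of real numbers are the $\ell^2$-Betti numbers of a group of type $\FP_\infty$, or of type $\Finf$?
\end{question}

Austin \cite{Au}, Grabowski \cite{Gr} and Pichot, Schick and \.Zuk \cite{PSZ} found matrices over group rings whose kernels have irrational dimension. These give irrational $\ell^2$-Betti numbers of covering spaces, but not of groups. Fournier-Facio and Sauer \cite{FS} recently realized every positive real number as $\bt_2$ of a simple Kazhdan group, which is not finitely presented. They describe the existence of a group of type $\FP_{n+1}(\mathbb Q)$ with irrational $\bt_n$, asked in \cite[Question 4]{Gr}, as the main open question on the subject.

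We show that from degree three on, the whole sequence can be prescribed. Call $(\beta_n)$ \emph{computable} if an algorithm produces, from $n$ and $m$, a rational number within $2^{-m}$ of $\beta_n$.

\begin{thma}
Let $(\beta_n)_{n\geq1}$ be a sequence of non-negative real numbers with $\beta_1$ and $\beta_2$ rational. Then there is an infinite group $G$ of type $\FP_\infty$ such that $\bt_n(G)=\beta_n$ for all $n\geq1$. If the sequence is computable, then $G$ can be chosen of type $\Finf$.
\end{thma}

Thus type $\FP_\infty$ imposes no condition on the set of positive degrees in which $\bt_n(G)\neq0$, and no bound on the growth of the sequence. Theorem A includes a positive answer to Grabowski's question for $n\geq 3$, but most of the work goes into controlling all degrees at once. For example, there is a group of type $\Finf$ with $\bt_3(G)=\pi$ and all other $\ell^2$-Betti numbers zero. Its $\ell^2$-Euler characteristic is irrational, which is impossible for a cocompact proper $G$-complex.

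The same construction applies to cohomology with group ring coefficients.

\begin{thmb}
Let $(r_n)_{n\geq1}$ be a sequence of non-negative integers. Then there is a group $G$ of type $\FP_\infty$ such that $H^n(G;\Z G)\cong(\Z G)^{r_n}$ as a $\Z G$-module, for all $n\geq1$. If the sequence is computable, then $G$ can be chosen of type $\Finf$.
\end{thmb}

\begin{remark}
There are only countably many groups of type $\Finf$, so the last assertion of each theorem needs some hypothesis. We do not claim that computability is necessary. We also do not decide whether the condition on $\beta_1$ and $\beta_2$ can be removed. It comes from our use of simply connected complexes in Section \ref{sec:complexes}. All our groups contain finite subgroups of unbounded order.
\end{remark}

The paper is organized as follows. Section \ref{sec:wreath} converts complexes with a group action into groups, using right-angled Artin groups. A finite complex has integral Euler characteristic, so an irrational Betti number in one degree forces an error term in another. Our plan is to push this error to infinity by the periodic resolution $p,\,1-p,\,p,\dots$ of an idempotent.

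Idempotents in a complex group ring have rational trace, by Zalesskii's theorem. The main algebraic step, in Section \ref{sec:idempotent}, is to find an idempotent in a \emph{universal localization} of a group ring whose trace can be varied over an interval. The use of finite subgroups to produce projections of trace $2^{-n}$ follows \cite{DS,Au,Gr,PSZ}. The new point is that the equation $p^2=p$ follows from finitely many algebraic identities. This lets us realize each step of the periodic resolution by a cocompact complex in Section \ref{sec:complexes}.

In Section \ref{sec:tower} we assemble infinitely many such steps into one group of type $\FP_\infty$. Amalgamating acyclic groups along a subgroup shifts its homology and improves its finiteness properties. This device was used by Baumslag, Dyer and Miller \cite{BDM}, and is iterated finitely many times in \cite{Fn}. We iterate it infinitely often, using Kleene's recursion theorem and the universal groups of OpenAI \cite{OA} and of Bartholdi and Mikhailov \cite{BM}. Theorems A and B are proved in Section \ref{sec:proofs}. The Appendix gives a proof of the embedding theorem in the form that we use.

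\section{$\ell^2$-homology of graph-wreath products}\label{sec:wreath}

Let $G$ be a countable group, and let $\cU=\cU(G)$ be the algebra of operators affiliated to its von Neumann algebra $\mathcal N(G)$. We use the following facts from \cite[Chapters 6 and 8]{Lu02}. There is an additive dimension function on left $\cU$-modules, and $\dim \cU p=\tr p$ for a projection $p\in\mathcal N(G)$. An element of $\mathcal N(G)$ with zero kernel on $\ell^2G$ is invertible in $\cU$. For every subgroup $K\leq G$ we have $\bt_n(K)=\dim H_n(K;\cU)$. Whenever we take homology with coefficients in $\cU$, the groups involved are understood to be subgroups of $G$.

\begin{lemma}\label{lem:central}
If $K$ has a central element $s$ of infinite order, then $H_*(K;\cU)=0$.
\end{lemma}

\begin{proof}
Right multiplication by $1-s$ is an automorphism of the coefficient module, and it induces zero on homology.
\end{proof}

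\begin{definition}
Let $\Gamma$ be a non-trivial group. A $\Gamma$-CW complex or simplicial $\Gamma$-complex $Y$ is \emph{admissible} if it has finitely many orbits of cells, and each cell either has trivial stabilizer or is fixed pointwise by $\Gamma$. Then $C(Y):=C_*(Y,Y^\Gamma)$ is a finite free $\Z\Gamma$-complex. Given a ring homomorphism $\Z\Gamma\to\cU$, we put
$$h_n(Y)=H_n(\cU\otimes_{\Z\Gamma}C(Y)).$$
\end{definition}

The suspension $\Sigma Y=S^0*Y$ has two fixed poles, and $h_{n+1}(\Sigma Y)\cong h_n(Y)$. Identifying fixed vertices of $Y$ does not change $C(Y)$.

For an admissible flag complex $L$, let $A_L$ be the right-angled Artin group on $L$, and put
$$G(L)=A_L\rtimes\Gamma .$$
This is a graph-wreath product in the sense of \cite{KM}. If $L'\subset L$ is an invariant full subcomplex, then $G(L')$ is a subgroup of $G(L)$, and killing the other vertices defines a retraction onto it. Let $\Phi$ be the free group on two letters $s,t$, which we identify with the poles. Then
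\begin{equation}\label{eq:susp}
G(\Sigma L)=G(L)\times\Phi=(G(L)\times\langle s\rangle)*_{G(L)}(G(L)\times\langle t\rangle).
\end{equation}

The second part of the next result is an equivariant form of the calculation of Davis and Leary \cite{DL}.

\begin{proposition}\label{prop:wreath}
Let $\Gamma$ be a group of type $\FP_\infty$ with a central element of infinite order, and let $L$ be an admissible flag complex.
\begin{enumerate}
\item $G(L)$ has type $\FP_\infty$, and is finitely presented if $\Gamma$ is.
\item There are isomorphisms $H_n(G(L);\cU)\cong h_{n-1}(L)$, natural for inclusions of invariant full subcomplexes. Up to sign, they carry the Mayer--Vietoris boundary map of \eqref{eq:susp} to the suspension isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $G(L)$ acts on the contractible universal cover of the Salvetti complex of $A_L$. There are finitely many orbits of cells, and each stabilizer is trivial or conjugate to $\Gamma$. Hence $G(L)$ has type $\FP_\infty$ by \cite[Proposition 1.1]{Br}. To present it, add to $\Gamma$ one generator for each orbit of vertices and one commutator relation for each orbit of edges, and make the fixed vertices commute with the generators of $\Gamma$.

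For (ii), let $\mathcal D$ be the realization of the poset of cosets $aA_\sigma$, where $a\in A_L$ and $\sigma$ is a possibly empty simplex of $L$. It is contractible, by \cite{CD} for finite $L$ and by a direct limit in general. Let $\mathcal D'$ be the subcomplex spanned by the cosets with $\sigma\neq\emptyset$. The stabilizer in $G(L)$ of a simplex of $\mathcal D'$ is conjugate to $A_\sigma$ or to $A_\sigma\times\Gamma$, for some $\sigma\neq\emptyset$. By Lemma \ref{lem:central}, the Borel homology $H^{G(L)}_*(\mathcal D';\cU)$ vanishes.

The complex $\mathcal D$ is obtained from $\mathcal D'$ by attaching $G(L)\times_\Gamma CL$ along $G(L)\times_\Gamma L$, where $CL$ is the cone on $L$. Since $H_*(\Gamma;\cU)=0$, the Borel homology of $CL$ and of $L^\Gamma$ vanishes. Therefore
$$H_n(G(L);\cU)\cong H_n^{G(L)}(\mathcal D,\mathcal D';\cU)\cong H_n^\Gamma(CL,L;\cU)\cong H^\Gamma_{n-1}(L;\cU)\cong h_{n-1}(L).$$
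Each of these isomorphisms is induced by a chain map natural in $L$, so they commute up to sign with Mayer--Vietoris boundary maps.
\end{proof}

\begin{lemma}\label{lem:flag}
Let $L$ be an admissible simplicial complex and $L'$ an invariant subcomplex which is flag. Then $L$ has an admissible flag subdivision containing $L'$, unsubdivided, as a full subcomplex.
\end{lemma}

\begin{proof}
Subdivide barycentrically relative to $L'$. A simplex of the result consists of a simplex $\sigma$ of $L'$ and the barycentres of a chain $\tau_1\subset\dots\subset\tau_m$ of simplices not in $L'$, with $\sigma\subset\tau_1$. Either part may be empty. Since $L'$ is flag, every set of pairwise adjacent vertices has this form.
\end{proof}

\section{An idempotent with variable trace}\label{sec:idempotent}

We need two kinds of groups. The first is the characteristic two version of Baumslag's metabelian group \cite{Ba},
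$$B=\mathbb F_2[u^{\pm1},(1+u)^{-1}]\rtimes\Z^2 .$$
Here $\Z^2$ is the multiplicative group generated by $u$ and $1+u$, and we write $q_1=1$, $q_2=u$, $q_3=1+u$ for three of its elements. For a finite additive subgroup $V$ of the base, let $[V]\in\Z[\frac12]B$ be the average of its elements. Then
$$[V][V']=[V+V'],\qquad q[V]q^{-1}=[qV],\qquad \tr[V]=|V|^{-1}.$$
Let $V_n$ be the group of polynomials in $u$ of degree at most $n$, and define
$$m_{ij}=q_i^{-1}[V_1]q_j,\qquad d_i=m_{ii},\qquad c_i=\prod_{j\neq i}(1-d_j)\qquad(1\leq i,j\leq3).$$
We have $m_{ij}m_{kl}=(q_iq_k)^{-1}[q_kV_1+q_jV_1]q_jq_l$. Any two of the polynomials $q_i$ form a basis of $V_1$, so $q_kV_1+q_jV_1=V_2$ when $j\neq k$. It follows that
\begin{equation}\label{eq:m}
m_{ij}m_{jk}=m_{ik},\qquad\qquad m_{ij}m_{kl}=m_{kl}m_{ij}\quad\text{if } j\neq k\text{ and }l\neq i.
\end{equation}
In particular the $d_i$ are commuting idempotents. In the same way, induction on $n\geq 1$ gives
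\begin{equation}\label{eq:power}
m_{ij}^n=q_i^{-n}[V_n]q_j^n\qquad(i\neq j).
\end{equation}
It may help to picture three piles of counters. The operator $m_{ij}$ moves a counter from pile $j$ to pile $i$, the idempotent $d_i$ says that pile $i$ is non-empty, and $c_i$ says that the other two piles are empty.

The second kind of group depends on a set $T$ of positive integers. Put $w(a,b)=[b,aba^{-1}]$ and $w_n=w(a^n,b)$, and let
$$R_T=\langle a,b\mid w_n=1\text{ for all } n\geq1 \text{ with } n\notin T\rangle .$$
This is the semidirect product of $\langle a\rangle$ with a right-angled Artin group on the generators $a^nba^{-n}$, $n\in\Z$. So for $n\geq0$ we have $w_n\neq1$ exactly when $n\in T$, and the word problem is solvable uniformly from an oracle for $T$.

Write $\epsilon_{ij}$ for the matrix units. Let $H_T\leq GL_3(\mathbb F_2[R_T])$ be generated by $x=1+\epsilon_{12}$, $y=1+\epsilon_{23}$ and the diagonal matrices
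$$a_1=(a,1,1),\quad b_1=(b,1,1),\quad a_2=(1,a,1),\quad b_2=(1,b,1).$$
Its word problem is also solvable uniformly from $T$. The commutator $z=[x,y]=1+\epsilon_{13}$ has order two, and
\begin{equation}\label{eq:comm}
\begin{aligned}
&x\text{ commutes with }a_1a_2\text{ and } b_1b_2,\\
&y\text{ commutes with }a_1\text{ and } b_1,\\
&z\text{ commutes with }a_2,\ b_2,\ x\text{ and } y.
\end{aligned}
\end{equation}
Let $H$ be the group obtained when $T$ contains all positive integers, so that $R_T$ is free. It maps onto every $H_T$.

\begin{definition}
Put $\Gamma_0=B\times H$ and $\La=\Z\Gamma_0$. Let $\Omega\subset\La$ consist of $2$ and the elements $4(1-m_{ij}g)$, for $i\neq j$ and $g\in H$. Let $\hL$ be the ring obtained from $\La$ by universally adjoining inverses of the elements of $\Omega$.
\end{definition}

\begin{theorem}\label{thm:idempotent}
There is an idempotent $p\in\hL$ with the following property. For every set $T$ and every group $G\geq B\times H_T$, the map $\La\to\cU(G)$ extends to $\hL$, and the image $p_T$ of $p$ is a projection with
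$$\tr p_T=\sum_{n\in T}2^{-n-5}.$$
\end{theorem}

For $i\neq j$ and $g\in H$, define elements of $\hL$ by
$$\tau_{ij}(g)=c_i(1-m_{ij}g)^{-1}c_j,\qquad v(g)=\tau_{12}(1)\,\tau_{21}(g).$$
Informally, $v(g)$ is $g^n$, where $n$ is the number of counters.

\begin{lemma}\label{lem:v}
Each $v(g)$ is a unit of the ring $c_1\hL c_1$. If $g,h\in H$ commute, then $h$ commutes with $v(g)$, and $v(h)v(g)=v(hg)$.
\end{lemma}

\begin{proof}
Elements of $H$ commute with all the $m_{ij}$, so $h$ commutes with $v(g)$. Let $\{i,j,k\}=\{1,2,3\}$. By \eqref{eq:m}, the element $d_k$ commutes with $m_{ij}$ and $(1-d_i)m_{ij}=0$. Hence
\begin{equation}\label{eq:rules}
d_k\text{ commutes with }(1-m_{ij}g)^{-1},\qquad(1-d_i)(1-m_{ij}g)^{-1}=1-d_i.
\end{equation}

Put $\eta=(1-m_{ij}g)^{-1}c_j$. By \eqref{eq:rules} we have $d_k\eta=0$ and $(1-d_i)\eta=c_j=(1-m_{ij}g)\eta$. Thus $m_{ij}g\eta=d_i\eta$. Multiplying by $m_{ji}g^{-1}$ gives $d_j\eta=m_{ji}g^{-1}\eta$, so
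$$(1-m_{ji}g^{-1})\eta=(1-d_j)\eta=c_i\eta=\tau_{ij}(g).$$
Since $c_j\eta=c_j$, we obtain
\begin{equation}\label{eq:inverse}
\tau_{ji}(g^{-1})\,\tau_{ij}(g)=c_j.
\end{equation}
This shows that $v(g)$ is a unit.

Now put $\xi=(1-m_{21}g)^{-1}(1-m_{31}hg)^{-1}c_1$. The two inverses commute, by \eqref{eq:m} and the hypothesis on $g,h$. So \eqref{eq:rules} gives
\begin{align*}
(1-d_3)\xi&=(1-m_{21}g)^{-1}c_1=(1-m_{31}hg)\xi,\\
(1-d_2)\xi&=(1-m_{31}hg)^{-1}c_1=(1-m_{21}g)\xi.
\end{align*}
We read off that $c_2\xi=\tau_{21}(g)$ and $c_3\xi=\tau_{31}(hg)$, and also that
$$m_{32}h\,\xi=m_{32}h\,d_2\xi=m_{32}m_{21}hg\,\xi=m_{31}hg\,\xi=d_3\xi.$$
Thus $(1-m_{32}h)\xi=(1-d_3)\xi$. Multiplying by $1-d_1$ gives $(1-m_{32}h)(1-d_1)\xi=c_2\xi$. Hence $c_3\xi=\tau_{32}(h)c_2\xi$, that is,
\begin{equation}\label{eq:triangle}
\tau_{31}(hg)=\tau_{32}(h)\,\tau_{21}(g).
\end{equation}
This holds for every commuting pair. In particular $\tau_{32}(1)\tau_{21}(h)=\tau_{32}(h)\tau_{21}(1)$. Using \eqref{eq:inverse} and \eqref{eq:triangle}, we find
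$$\tau_{32}(1)\,\tau_{21}(h)\,\tau_{12}(1)\,\tau_{21}(g)=\tau_{32}(h)\,\tau_{21}(g)=\tau_{32}(1)\,\tau_{21}(hg).$$
Left multiplication by $\tau_{12}(1)\tau_{23}(1)$ gives $v(h)v(g)=v(hg)$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:idempotent}]
We first work in the unit group of $c_1\hL c_1$, writing $h$ for $c_1h$ when $h\in H$. Put $\gamma_i=w(v(a_i),b_i)$ for $i=1,2$. By Lemma \ref{lem:v}, the elements $v(a_1),b_1$ commute with $v(a_2),b_2$, and
$$\gamma_2\gamma_1=w(v(a_1a_2),b_1b_2).$$
By the same lemma and \eqref{eq:comm}, $x$ commutes with $\gamma_2\gamma_1$, $y$ commutes with $\gamma_1$, and $z$ commutes with $\gamma_2$. Therefore
$$z':=\gamma_1z\gamma_1^{-1}=[\gamma_1x\gamma_1^{-1},y]=[\gamma_2^{-1}x\gamma_2,y].$$
The first expression shows that $z'$ has square $c_1$, and the last shows that it commutes with $z$. So
$$p=\tfrac12(c_1-zz')$$
is an idempotent of $\hL$.

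Now fix $T$ and $G$. A vector fixed by $m_{ij}g$ lies in the range of $m_{ij}^n$ for all $n$. By \eqref{eq:power} this range has dimension $2^{-n-1}$. So $1-m_{ij}g$ has zero kernel, and $\La\to\cU$ extends to $\hL$. We compute in $\cU$ for the rest of the proof.

Put $f_0=1$ and $f_n=[V_n]$ for $n\geq1$. These projections decrease to zero, so the $e_n=c_1(f_n-f_{n+1})$, $n\geq0$, are orthogonal projections with sum $c_1$. The elements $u^{-1}$ and $(1+u)^{-1}$ are linearly independent modulo $V_n$. For $n\geq1$ this gives $\tr(c_1f_n)=2^{-n-3}$, and so $\tr e_n=2^{-n-4}$.

We have $m_{21}^j=q_2^{-j}f_j$ and $(1-d_1)m_{21}^j=q_2^{-j}(f_j-f_{j+1})$ for $j\geq0$. In particular $m_{21}^{n+1}e_n=0$. Since $1-d_3$ commutes with $m_{21}$ and fixes $e_n$, we get
$$\tau_{21}(g)e_n=\sum_{j=0}^n(1-d_1)m_{21}^je_ng^j=q_2^{-n}e_ng^n=\tau_{21}(1)e_ng^n.$$
Thus $v(g)e_n=e_ng^n$. It follows that $\gamma_1e_n=e_nw(a_1^n,b_1)$, and hence
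$$p_Te_n=\tfrac12e_n(1-z_n),\qquad\text{where }z_n=1+(1+w_n)\epsilon_{13}\in H_T.$$
The group element $z_n$ has order two if $n\in T$ and is trivial otherwise. Since $p_T=p_Tc_1$, we conclude that $p_T=\sum_{n\in T}\frac12e_n(1-z_n)$. This is a projection with the stated trace.
\end{proof}

\section{The complexes $W$ and $Z^\pm$}\label{sec:complexes}

Write $p^+=p$ and $p^-=1-p$. We now realize these idempotents by maps between admissible complexes. The method is to approximate a homology localization, in the style of Bousfield \cite{Bo}, by finite stages.

\begin{lemma}\label{lem:spaces}
There are admissible $\Gamma_0$-CW complexes $W$, $P^+$, $P^-$ and equivariant maps
$$W\xleftarrow{\ \alpha\ }P^\pm\xrightarrow{\ \delta\ }\Sigma W$$
such that the following hold for every ring homomorphism $\hL\to\cU$.
\begin{enumerate}
\item $h_2(W)=\cU$, and $h_n(W)=0$ for $n\neq2$.
\item $h_n(P^\pm)=0$ for $n\neq2,3$.
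\item The maps $\alpha_*\colon h_2(P^\pm)\to h_2(W)=\cU$ and $\delta_*\colon h_3(P^\pm)\to h_3(\Sigma W)=\cU$ are injective with image $\cU p^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0$ be a wedge of $2$-spheres indexed by $\Gamma_0$, so that $H_2(Y_0)=\La$. We enlarge $Y_0$ by two kinds of move. Each attaches two free orbits of cells to the current complex $Y$, and depends on elements $\sigma\in\Omega$ and $\xi\in H_2(Y)=\pi_2(Y)$.

(a) Attach a $2$-cell $e$ at the base point, and then a $3$-cell along $\sigma e-\xi$.

(b) If $\sigma\xi=0$, attach a $3$-cell $e$ along $\xi$. Then $\sigma e-c$ is a cycle for some $c\in C_3(Y)$. The $3$-skeleton is simply connected, so its Hurewicz map is onto in degree three. Attach a $4$-cell with boundary $\sigma e-c$.

The relative chain complex of either move is $\La\xrightarrow{\ \cdot\sigma\ }\La$. So for every $Y$ obtained in this way, the inclusion of $Y_0$ is a chain equivalence over $\hL$. Hence $Y$ satisfies (i), and there is a natural $\La$-linear map
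$$\theta\colon H_2(Y)\longrightarrow H_2(\hL\otimes_\La C(Y))=\hL.$$

Both $\La$ and $\Omega$ are countable. We can therefore perform a sequence of moves whose union $Y_\infty$ has the property that every $\sigma\in\Omega$ acts bijectively on $H_2(Y_\infty)$. Then $H_2(Y_\infty)$ is a $\hL$-module. Let $\kappa\colon\hL\to H_2(Y_\infty)$ be the $\hL$-linear map sending $1$ to the generator of $H_2(Y_0)$. A $\La$-linear map between $\hL$-modules is $\hL$-linear, so $\theta\kappa$ is the identity.

Next consider the elements $\theta(\xi)$ arising from complexes built by finitely many moves of type (a) alone. This set contains $1$, and is closed under left multiplication by $\La$ and by each $\sigma^{-1}$. It is closed under addition, since two such complexes can be glued along $Y_0$. So it is all of $\hL$. Choose such a complex $Y$ and a class $\eta\in H_2(Y)$ with $\theta(\eta)=1-p^\pm$. Form $P^\pm$ by attaching a free orbit of $3$-cells to $Y$ along $\eta$. The exact sequence of the pair gives (ii) and
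\begin{equation}\label{eq:P}
0\to h_3(P^\pm)\to\cU\xrightarrow{\ \cdot(1-p^\pm)\ }\cU\to h_2(P^\pm)\to0.
\end{equation}

The formula $\xi\mapsto\kappa(\theta(\xi)p^\pm)$ defines a $\La$-linear map
$$H_2(P^\pm)=H_2(Y)/\La\eta\longrightarrow H_2(Y_\infty)=\pi_2(Y_\infty).$$
Apart from its base point, $P^\pm$ has only free cells of dimensions two and three. So this homomorphism is induced by an equivariant map $\alpha\colon P^\pm\to Y_\infty$. Let $W$ be a finite stage of $Y_\infty$ containing the images of both $P^+$ and $P^-$. Then $\alpha_*\colon\cU/\cU(1-p^\pm)\to\cU$ is right multiplication by $p^\pm$, as required.

Finally, let $\delta$ be the composite $P^\pm\to P^\pm/Y\simeq\Sigma Y_0\subset\Sigma W$. It induces the injection $h_3(P^\pm)\to\cU$ in \eqref{eq:P}, whose image is $\cU p^\pm$.
\end{proof}

\begin{proposition}\label{prop:blocks}
Suppose that $B\times H_T\leq\Gamma$. There are an admissible flag $\Gamma$-complex $W_T$ and admissible simplicial $\Gamma$-complexes $Z_T^\pm\supset W_T\sqcup\Sigma W_T$ such that:
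\begin{enumerate}
\item $h_*(W_T)=\cU$, concentrated in degree two;
\item $h_*(Z_T^\pm)$ is concentrated in degrees two and three;
\item the maps $h_2(W_T)\to h_2(Z^\pm_T)$ and $h_3(\Sigma W_T)\to h_3(Z^\pm_T)$ are onto, and both have kernel $\cU p_T^\pm$.
\end{enumerate}
Finite lists of orbit representatives for the simplices can be computed uniformly from an oracle for $T$, in terms of the generators of $B\times H_T$.
\end{proposition}

\begin{proof}
Let $Z^\pm$ be the double mapping cylinder of $\alpha$ and $\delta$. By Lemma \ref{lem:spaces} and the Mayer--Vietoris sequence, the $\Gamma_0$-complexes $W$ and $Z^\pm$ satisfy (i)--(iii) for the map $\hL\to\cU$ of Theorem \ref{thm:idempotent}. It remains to triangulate them and change the group.

Up to homotopy, attaching a cell to a simplicial complex is the same as attaching the simplicial mapping cone of a simplicial map from an ordered triangulated sphere. This does not subdivide the target, and is natural for simplicial maps of the target. So we may assume that $W$ is the barycentric subdivision of a complex built from a fixed vertex by attaching finitely many free orbits of such cones. Likewise, we may assume that $Z^\pm$ is built from $W\sqcup\Sigma W$ by adding a fixed edge and finitely many free orbits of cones. These choices are made once, independently of $T$.

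Now repeat the same operations over $\Gamma$. At each stage there is a simplicial map from the $\Gamma_0$-complex to the $\Gamma$-complex, equivariant for $\Gamma_0\to B\times H_T\leq\Gamma$, and we use it to push forward the next attaching map. Call the results $W_T$ and $Z^\pm_T$. By induction and the five lemma, the maps
$$\Z\Gamma\otimes_\La C(W)\to C(W_T),\qquad\Z\Gamma\otimes_\La C(Z^\pm)\to C(Z^\pm_T)$$
are chain equivalences, so (i)--(iii) persist. The complex $W_T$ is flag because it is a barycentric subdivision. To list the simplices one only has to decide finitely many equations in $B\times H_T$.
\end{proof}

\section{Infinite towers of amalgams}\label{sec:tower}

Let $\cO$ be a set of natural numbers, used as an oracle. A group is \emph{$\cO$-recursively presented} if it has a presentation on countably many generators whose relators can be enumerated with the help of $\cO$.

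\begin{theorem}[OpenAI \cite{OA}, Bartholdi--Mikhailov \cite{BM}]\label{thm:universal}
For each $\cO$ there is an $\cO$-recursively presented group $U$ of type $\FP_\infty$ which contains every $\cO$-recursively presented group. For $\cO=\emptyset$ it can be chosen finitely presented.
\end{theorem}

Let $\Pi_0,\Pi_1,\dots$ be the groups given by the standard numbering of the $\cO$-enumerable sets of relators on a fixed countable alphabet. The Higman--Neumann--Neumann construction embeds their free product, by explicit words, in a finitely generated $\cO$-recursively presented group \cite[Theorem IV.3.1]{LS}, and this group embeds in $U$. So we can fix embeddings
$$j_\nu\colon\Pi_\nu\to U$$
whose values on generators are words computable from $\nu$.

\begin{definition}
A \emph{tower} consists of the following data, for each $k\geq0$:
\begin{enumerate}
\item groups $E_k\leq G_k$, both of type $\FP_\infty$;
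\item an embedding $E_{k+1}\times\Phi\to G_k$;
\item a retraction $\rho_k\colon G_k\to E_k$ which is trivial on $\Phi$.
\end{enumerate}
It is \emph{$\cO$-computable} if, given $k$ and the oracle, one can compute finite generating sets for $E_k$ and $G_k$, enumerate their relators, and compute words describing all these maps.
\end{definition}

\begin{theorem}\label{thm:tower}
For every $\cO$-computable tower there are groups $X_k\geq G_k$ of type $\FP_\infty$ and embeddings $X_{k+1}\to U\times E_{k+1}$, for $k\geq 0$, such that
$$X_k=G_k*_{E_{k+1}\times\Phi}D_k,\qquad D_k=(U\times E_{k+1}\times\langle s\rangle)*_{X_{k+1}}(X_{k+1}\times\langle t\rangle).$$
The embedding $E_{k+1}\times\Phi\to D_k$ is given by the inclusion $E_{k+1}\leq X_{k+1}$ and the letters $s,t$. If $U$ and all the $E_k$ and $G_k$ are finitely presented, then so are the $X_k$.
\end{theorem}

\begin{proof}
Each $X_k$ is described in terms of the next, so there is no first group to construct. We define all the presentations at once, and check injectivity afterwards.

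Put $N_k=U\times E_{k+1}\times\langle s\rangle$. The generators of $X_k$ will be those of $G_k$ and of $N_k$. Extend $\rho_k$ to the generators of $N_k$ by the composite
$$N_k\longrightarrow E_{k+1}\longrightarrow G_k\xrightarrow{\ \rho_k\ }E_k,$$
where the first map is the projection. For each $k$, identify the generators of $X_k$ with an initial segment of our fixed alphabet. Given an index $\nu$, put
$$\lambda(g)=(j_\nu(g),\rho_{k+1}(g),1)\in N_k$$
for each generator $g$ of $X_{k+1}$, and extend $\lambda$ to words. Let $\mathcal P(k,\nu)$ be the presentation in which the unused letters are killed, and which has the following relations:
\begin{itemize}
\item the relations of $G_k$ and of $N_k$;
\item $s\in G_k$ equals $s\in N_k$;
\item each generator $e$ of $E_{k+1}$, regarded in $G_k$, equals $\lambda(e)$, where $e$ is written as a word in the generators of $G_{k+1}$;
\item $t\in G_k$ commutes with $\lambda(g)$, for each generator $g$ of $X_{k+1}$.
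\end{itemize}
These relations can be $\cO$-enumerated uniformly in $k$ and $\nu$.

Let $\varphi_c$ denote the $c$-th partial computable function. There is a total computable function sending $(c,k)$ to an index for the procedure ``compute $\varphi_c(k+1)$, then enumerate $\mathcal P(k,\varphi_c(k+1))$''. By the recursion theorem \cite[Chapter 11]{Ro}, there is a $c$ for which this index equals $\varphi_c(k)$ for every $k$. Write $\nu(k)=\varphi_c(k)$ and define $X_k=\Pi_{\nu(k)}$. Then $X_k$ has the presentation $\mathcal P(k,\nu(k+1))$.

The map $\rho_k$ respects each of the relations above, because it kills $s$ and $t$ and because $\rho_{k+1}$ is the identity on $E_{k+1}\leq G_{k+1}$. This check uses no property of the group $X_{k+1}$. So for every $k$ we have a homomorphism $\rho_k\colon X_k\to E_k$ which is left inverse to $E_k\to X_k$. In particular $E_k$ embeds in $X_k$.

It follows that $\lambda=(j_{\nu(k+1)},\rho_{k+1})$ is a homomorphism $X_{k+1}\to U\times E_{k+1}$. It is injective because its first coordinate is. Thus the amalgam $D_k$ is defined. The subgroups $\lambda(E_{k+1})\times\langle s\rangle$ and $E_{k+1}\times\langle t\rangle$ of its two factors both meet $X_{k+1}$ exactly in $E_{k+1}$. By the normal form theorem, they generate a copy of $E_{k+1}\times\Phi$. Now $\mathcal P(k,\nu(k+1))$ is a presentation of the stated amalgam, and so $G_k$ embeds in $X_k$.

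Finally, $D_k$ is an HNN extension of $N_k$ with associated subgroup $X_{k+1}$. If $X_{k+1}$ has type $\FP_n$, then $D_k$ and $X_k$ have type $\FP_{n+1}$, by \cite[Proposition 2.13]{Bi}. All the $X_k$ are finitely generated. Induction on $n$, for all $k$ simultaneously, shows that they have type $\FP_\infty$. The last assertion is visible in the presentation.
\end{proof}

\section{Realization of sequences}\label{sec:proofs}

\begin{proof}[The proof of Theorem A]
Assume first that $\beta_1=\beta_2=0$. We divide the argument into four steps.

\medskip\noindent\textbf{Step 1: the projections.}
The traces in Theorem \ref{thm:idempotent} fill the interval $[0,1/32]$. So we can choose disjoint non-empty finite sets $I_0,I_1,\dots$ of indices, and a set $T_i$ for each index $i$, such that the projections $p_i=p_{T_i}$ satisfy
\begin{equation}\label{eq:sum}
\sum_{i\in I_k}\tr p_i=\beta_{k+3}\qquad(k\geq0).
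\end{equation}
Let $\cO$ be an oracle encoding all the $I_k$ and $T_i$.

If the sequence is computable, we can take $\cO=\emptyset$. To see this, compute a positive integer $m\geq32\beta_{k+3}$, and then an expansion $32\beta_{k+3}/m=\sum_{n\geq1}\varepsilon_n2^{-n}$ with digits $\varepsilon_n\in\{0,1,2\}$. At each stage the rescaled remainder lies in $[0,4]$. An approximation to within $1/4$ places it in one of $[0,2]$, $[1,3]$, $[2,4]$, and this supplies the next digit. Now use $m$ copies each of the sets $\{n:\varepsilon_n\geq1\}$ and $\{n:\varepsilon_n=2\}$.

Let $U$ be the group of Theorem \ref{thm:universal}, and put $\Gamma=U\times\Z$. The maps $j_\nu$ embed the groups $B\times H_{T_i}$ in $\Gamma$, uniformly in $i$. Let $W_i$ and $Z_i^\pm$ be the corresponding complexes from Proposition \ref{prop:blocks}.

\medskip\noindent\textbf{Step 2: the tower.}
Write $I_{\leq k}=I_0\cup\dots\cup I_k$. For $i\in I_j$ and $k\geq j$, let $\varepsilon(i,k)$ be the sign $-$ if $k-j$ is even, and $+$ if $k-j$ is odd. Put $Q_k=\bigsqcup_{i\in I_{\leq k}}W_i$. In the disjoint union
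$$\bigsqcup_{i\in I_{\leq k}}Z_i^{\varepsilon(i,k)}\ \sqcup\bigsqcup_{i\in I_{k+1}}\Sigma W_i,$$
identify all the north poles, and identify all the south poles. The result contains the flag complex $Q_k\sqcup\Sigma Q_{k+1}$. Let $L_k$ be its subdivision relative to this subcomplex, as in Lemma \ref{lem:flag}, and set
$$E_k=G(Q_k),\qquad G_k=G(L_k).$$
By \eqref{eq:susp}, $G_k$ contains $G(\Sigma Q_{k+1})=E_{k+1}\times\Phi$. Killing the vertices outside $Q_k$ gives a retraction $G_k\to E_k$ which is trivial on $\Phi$. By Propositions \ref{prop:wreath} and \ref{prop:blocks}, this is an $\cO$-computable tower.

Let $X_k$ be the groups of Theorem \ref{thm:tower}, and put $G=X_0$. This group has type $\FP_\infty$, and type $\Finf$ if $\cO=\emptyset$. It contains every $X_k$, and the copies of $\Gamma$ in the groups $G_k$ are all identified in $G$. We take homology with coefficients in $\cU=\cU(G)$, and omit them from the notation.

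\medskip\noindent\textbf{Step 3: homology of the pieces.}
Define
$$M_k=\bigoplus_{i\in I_{\leq k}}\cU,\qquad J_k=\bigoplus_{i\in I_{\leq k}}\cU p_i^{\varepsilon(i,k)},\qquad\text{so that } J_k\subset M_k\subset M_{k+1}.$$
By Propositions \ref{prop:wreath} and \ref{prop:blocks}, the homology of $E_k$, $E_{k+1}\times\Phi$ and $G_k$ vanishes except for
\begin{align*}
H_3(E_k)&=M_k,& H_3(G_k)&=M_k/J_k,\\
H_4(E_{k+1}\times\Phi)&=M_{k+1},& H_4(G_k)&=M_{k+1}/J_k.
\end{align*}
In each row the inclusion of groups induces the quotient map.

Both factors of $D_k$ have zero homology by Lemma \ref{lem:central}, so the Mayer--Vietoris boundary is an isomorphism $H_n(D_k)\cong H_{n-1}(X_{k+1})$. The inclusion $E_{k+1}\times\Phi\to D_k$ respects the two amalgam decompositions. Hence the map it induces on $H_4$ is identified, up to sign, with $H_3(E_{k+1})\to H_3(X_{k+1})$.

For $i\in I_{\leq k}$ the signs $\varepsilon(i,k)$ and $\varepsilon(i,k+1)$ are opposite, while $\varepsilon(i,k+1)=-$ for $i\in I_{k+1}$. Therefore
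\begin{equation}\label{eq:J}
J_k\cap J_{k+1}=0,\qquad M_{k+1}/(J_k+J_{k+1})\cong\bigoplus_{i\in I_{k+1}}\cU p_i.
\end{equation}

\medskip\noindent\textbf{Step 4: homology of $G$.}
The Mayer--Vietoris sequence of $X_k$ reads
$$\cdots\to H_n(E_{k+1}\times\Phi)\to H_n(G_k)\oplus H_{n-1}(X_{k+1})\to H_n(X_k)\to H_{n-1}(E_{k+1}\times\Phi)\to\cdots.$$
For $n\leq2$ it gives $H_n(X_k)\cong H_{n-1}(X_{k+1})$, so these modules vanish for all $k$. It then gives $H_3(X_k)=H_3(G_k)=M_k/J_k$.

For $n=4$ the first map is therefore, up to signs, the pair of quotient maps
$$M_{k+1}\longrightarrow M_{k+1}/J_k\ \oplus\ M_{k+1}/J_{k+1}.$$
By \eqref{eq:J} it is injective, and its cokernel is $\bigoplus_{i\in I_{k+1}}\cU p_i$. We conclude that
$$H_4(X_k)\cong\bigoplus_{i\in I_{k+1}}\cU p_i,\qquad H_n(X_k)\cong H_{n-1}(X_{k+1})\quad(n\geq5).$$
By \eqref{eq:sum}, we have $\bt_3(G)=\dim M_0/J_0=\beta_3$, and $\bt_n(G)=\dim H_4(X_{n-4})=\beta_n$ for $n\geq4$.

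\medskip
It remains to allow $\beta_1$ and $\beta_2$ to be non-zero. Let $F_m$ be the free group of rank $m$. By the K\"unneth formula, $F_{m+1}\times\Z/l$ has $\bt_1=m/l$, and $F_{m+1}\times F_2\times\Z/l$ has $\bt_2=m/l$. All their other $\ell^2$-Betti numbers vanish. By Lemma \ref{lem:central}, $\ell^2$-Betti numbers add under amalgamation along an infinite cyclic subgroup. Amalgamating $G$ in this way with one group of each kind preserves types $\FP_\infty$ and $\Finf$, and gives the required group.
\end{proof}

\begin{proof}[The proof of Theorem B]
Thompson's group $F$ has type $\Finf$ and $H^*(F;\Z F)=0$, by \cite{BG}. So its cohomology vanishes on all free modules. By the Hochschild--Serre spectral sequence, the same holds for any group with $F$ as a direct factor.

Let $E_k=F$, and let $G_k$ be the free product of $F\times\Phi$ with $r_{k+1}$ further copies of $F$. Embed both $E_k$ and $E_{k+1}\times\Phi$ in the first free factor in the obvious way, and let $\rho_k$ kill $\Phi$ and the other free factors. This tower is computable from the sequence $(r_n)$. Apply Theorem \ref{thm:tower} and put $G=X_0$.

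Take cohomology with coefficients in the bimodule $\Z G$. The free factors of $G_k$ have zero cohomology, so $H^*(G_k)$ is $(\Z G)^{r_{k+1}}$, concentrated in degree one. The groups $E_{k+1}\times\Phi$ and $U\times E_{k+1}\times\langle s\rangle$ also have zero cohomology. The Mayer--Vietoris sequences of the HNN extension $D_k$ and of the amalgam $X_k$ give isomorphisms of $\Z G$-modules
$$H^n(X_k)\cong H^n(G_k)\oplus H^n(D_k)\cong H^n(G_k)\oplus H^{n-1}(X_{k+1}).$$
Hence $H^n(G;\Z G)\cong H^1(G_{n-1})\cong(\Z G)^{r_n}$ for all $n\geq 1$.
\end{proof}

\section{Appendix: the universal group}

We prove Theorem \ref{thm:universal}, including its dependence on the oracle. The use of an ascending HNN extension of a universal group comes from \cite{FZ}. The idea of killing cycles by additivity under diagonal maps is that of \cite{OA}. We replace the systems of idempotents used there by a bipartite graph.

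\begin{proof}[The proof of Theorem \ref{thm:universal}]
Let $E$ be a finitely generated $\cO$-recursively presented group containing the free product of the $\Pi_\nu$. For $\cO=\emptyset$, we take $E$ finitely presented by Higman's embedding theorem \cite[Theorem IV.7.1]{LS}.

\medskip\noindent\textbf{(1) An endomorphism of $E$.}
Let $\Theta$ be the incidence graph of the projective plane of order three, with one vertex deleted. It is bipartite, with classes of sizes $12$ and $13$. Its girth is six, and all degrees are at least three.

Define a simple complex of groups over the cone on the barycentric subdivision of $\Theta$. The cone point carries $E$, the midpoint of an edge $e$ carries $E\times E$, and a vertex $v$ carries the product of copies of $E$ indexed by the edges at $v$. The group $E$ is embedded diagonally in the others. The group of $e$ embeds in that of an endpoint $v$ by sending $(g,h)$ to the element with $g$ in position $e$ and $h$ elsewhere.

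Give each triangle the Euclidean angles $\pi/6$, $\pi/2$, $\pi/3$ at the cone point, the midpoint and the vertex. The links in the local developments have girth at least $12$, $4$ and $6$ respectively. The last bound holds because the groups of two edges at $v$ meet only in the diagonal. So the complex is non-positively curved, and the local groups embed in their direct limit $K$, by \cite[Theorem II.12.28]{BH}.

Let $\iota\colon E\to K$ be the embedding at the cone point, and put $\iota_e(g)=(g,1)$ in the group of $e$. At each vertex $v$, the maps $\iota_e$ with $e\ni v$ are the coordinate inclusions and $\iota$ is the diagonal. The group $K$ is finitely generated and $\cO$-recursively presented, so it embeds in $E$. Let $\phi\colon E\to E$ be the composite of $\iota$ with such an embedding.

\medskip\noindent\textbf{(2) Powers of $\phi$ kill cycles.}
For a finitely generated group, let $\cR_r$ be the simplicial set of tuples of diameter at most $r$ in a word metric, based at the identity. It is connected for $r\geq1$. Call a homomorphism \emph{null in degree $k$} if for every $r$ there is an $r'$ such that it induces zero from $\widetilde H_k(\cR_r)$ to $\widetilde H_k(\cR_{r'})$. We claim that for every $k$, some power of $\phi$ is null in all degrees $\leq k$.

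Suppose that $k\geq1$ and that $f=\phi^m$ is null in degrees $<k$. In the K\"unneth sequence for $\widetilde H_k(\cR_r\wedge\cR_r)$, both outer terms involve only homology in degrees $<k$. So $f^2\wedge f^2$ kills this group, for a suitable increase of $r$. Consequently, for $\zeta\in H_k(\cR_r(E))$, the class $\zeta'=f^2_*\zeta$ is primitive: its image under any diagonal map is the sum of its images under the coordinate inclusions. For some $r'$ independent of $\zeta$, we therefore have
$$\iota_*\zeta'=\sum_{e\ni v}(\iota_e)_*\zeta'\quad\text{in }H_k(\cR_{r'}(K))$$
at every vertex $v$. Summing over each of the two classes of vertices gives $12\,\iota_*\zeta'=13\,\iota_*\zeta'$. Thus $\iota_*\zeta'=0$, and $\phi^{2m+1}$ is null in degrees $\leq k$.

\medskip\noindent\textbf{(3) The ascending HNN extension.}
Put $U=\langle E,t\mid tgt^{-1}=\phi(g),\ g\in E\rangle$. It is $\cO$-recursively presented, and finitely presented if $E$ is. Let $M$ be any direct product of copies of $\Z U$. The chain complex of $\cR_r(E)$ is finitely generated and free over $\Z E$ in each degree, and the union of the $\cR_r(E)$ is contractible. So
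$$H_k(E;M)=\varinjlim_r\ \prod H_k\bigl(\Z U\otimes_{\Z E}C_*(\cR_r(E))\bigr).$$
The Mayer--Vietoris sequence of $U$ involves the map $1-\psi$ on $H_k(E;M)$, where $\psi(m\otimes c)=mt^{-1}\otimes\phi_*c$. For $k\geq1$, the map $\psi$ is nilpotent by (2), so $1-\psi$ is invertible. For $k=0$, the map $1-\psi$ is a product of copies of the boundary map of the Bass--Serre tree, so it is injective. Hence $H_k(U;M)=0$ for all $k\geq1$. Since $U$ is finitely generated, the Bieri--Eckmann criterion \cite[Theorem 1.3]{Bi} shows that it has type $\FP_\infty$.
\end{proof}

\end{document}
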